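# Local L²-bounded commuting projections, uniform in the mesh and in the polynomial degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct projections onto the finite element de Rham complex that are local, commute with the exterior derivative, and are bounded in $L^2$ independently of both the mesh size and the polynomial degree. The result holds on shape-regular simplicial meshes in every dimension. It covers all form degrees, both polynomial families, mixed boundary conditions, and variable degrees with bounded jumps. Consequences include $hp$ discrete compactness and the identification of the interpolation norms of $hp$ spaces in every dimension.

## 1. Introduction

### 1.1 The result

Let $\mathcal T$ be a finite simplicial complex in a Euclidean space whose union $\Omega$ is a topological $n$-manifold, possibly with boundary. Lipschitz polyhedra and their surfaces are examples. Let $\Gamma\subset\partial\Omega$ be a subcomplex that is empty or a topological $(n-1)$-manifold, possibly with boundary.

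We call all simplices *faces*, and $n$-simplices *elements*. The union of the elements meeting an element $T$ is $\omega_T$. Let $\gamma$ bound the ratio of the diameter $h_T$ to the inradius of $T$, the number of elements at a vertex, and $h_T/h_{T'}$ for elements that meet.

Let $A^k$ be the space of piecewise polynomial $k$-forms, of any degree, with single-valued traces on all faces and zero trace on $\Gamma$. Let $H_\Gamma\Lambda^k$ be its closure in the norm $\|u\|+\|du\|$. This gives the usual spaces $H^1_\Gamma$, $H_\Gamma(\mathrm{curl})$ and $H_\Gamma(\mathrm{div})$; see §2.

To each face $f$ assign integers $p_f^0,\dots,p_f^n\ge1$ such that
$$p_f^{k-1}-p_f^k\in\{0,1\},\qquad p_g^k\le p_f^k\le p_g^k+m\quad\text{for } g\subset f. \tag{1}$$
In the notation of [1], let $V^k(f)=\mathcal P^-_{p_f^k}\Lambda^k(f)$ if $k=0$ or $p_f^{k-1}=p_f^k$, and $V^k(f)=\mathcal P_{p_f^k}\Lambda^k(f)$ otherwise. Put
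$$V^k=\{u\in A^k:\ \operatorname{tr}_fu\in V^k(f)\text{ for every face }f\}.$$
For $m=0$ these are the standard complexes of Lagrange, Nédélec, Raviart–Thomas, Brezzi–Douglas–Marini and discontinuous elements. For $m>0$ they include the minimum-rule $hp$ spaces with linear degree vectors on geometric meshes.

**Theorem.** *There are linear projections $\pi^k$ of $L^2\Lambda^k(\Omega)$ onto $V^k$, $0\le k\le n$, such that $d\pi^ku=\pi^{k+1}du$ for $u\in H_\Gamma\Lambda^k$, and*
$$\|\pi^ku\|_{L^2(T)}\le C\,\|u\|_{L^2(\omega_T)}$$
*for all $u\in L^2\Lambda^k(\Omega)$ and all elements $T$. The constant $C$ depends only on $n$, $\gamma$ and $m$.*

### 1.2 Previous results

$L^2$-bounded commuting projections are the hypothesis under which finite element exterior calculus proves its improved error estimates and eigenvalue convergence [2, Theorems 3.11 and 3.19].

For a fixed degree they are well understood. Schöberl and Christiansen–Winther [3] constructed nonlocal ones. Falk–Winther [4] constructed local ones bounded in the graph norm. Arnold–Guzmán [5] and Ern–Guzmán–Potu–Vohralík [6] obtained locality and $L^2$-boundedness together. These works do not give constants independent of the degree. Nor do [7, 8], whose projections are $L^2$-stable up to data oscillation.

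The best degree-independent results I know are the following.

- Projection-based interpolation [9, 10] commutes and has optimal or nearly optimal rates in $p$, but requires extra regularity.
- For $n\le3$ there are $p$-robust discrete Poincaré inequalities and commuting projections whose bounds involve $du$ as well as $u$. See the review [11] and the local $H(\mathrm{div})$ projector of Demkowicz–Vohralík [12].
- The Falk–Winther bubble transform gives degree-independent $H^1$-bounded scalar projections [13]. For forms it gives an $L^2$-stable commuting decomposition [14], but not a projection onto $V^k$.
- Li–Zheng [15] lower the degree of a scalar polynomial by a bounded amount. Their operator is stable in $L^2$ and $H^1$ on a triangle, and in $H^1$ on a tetrahedron.
- Karkulik–Melenk–Rieder [16] identify the interpolation norms of $hp$ spaces in two dimensions.
- Boffi–Costabel–Dauge–Demkowicz–Hiptmair [17] prove discrete compactness for the $p$-version.

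What is new here is the degree-independent bound in $L^2$ alone. To my knowledge it was open for the full complex even on tetrahedral meshes with uniform degree, and even without locality.

### 1.3 The method

Our last two steps resemble, in outline, the design of Stevenson and van Venetië [18], who constructed a Fortin projector for preconditioning operators of negative order. They start from a piecewise linear partition of unity, which provides approximation. They then cancel its unwanted moments with local bubbles. No global matrix is inverted, so locality is preserved and no grading condition is needed. Their bubble estimates depend on the degree.

Here the unwanted moments are top-degree coefficients. We glue local operators with hat functions to obtain a commuting map that reproduces $V$ but overshoots the permitted degree by a bounded amount (§6). We then cancel the excess coefficients by face bubbles, with degree-independent bounds (§7). The local operators are built in §§3–5.

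The theorem is an existence result. We make no claim about the cost of applying $\pi$, or about unbounded degree jumps.

## 2. Notation

Until §8, every face carries the metric of a regular simplex with unit edges. Unmarked norms are $L^2$ norms, $\|\cdot\|_f$ is the $L^2$ norm on $f$, and $\lesssim$ hides constants independent of polynomial degrees.

For a pure $n$-dimensional complex $\mathcal K$ and a subcomplex $\mathcal D$, let $A(\mathcal K,\mathcal D)$ be the complex of piecewise polynomial forms with single-valued traces that vanish on $\mathcal D$. Thus $A=A(\mathcal T,\Gamma)$. Complexes contain the empty face, except for the *void* complex, which has no faces. Joins are written $*$, and a join with the void complex is void.

The *weight* of a polynomial $k$-form of degree $j$ is $j+k$. The forms of weight at most $w$ form a subcomplex $F_w$. For $u\in F_w$ on a simplex, $[u]_w$ denotes its homogeneous part of weight $w$. This is a form on the direction space of the simplex and is independent of the origin. Taking this part commutes with traces, with $d$, and with the Koszul operator $\kappa$ (contraction with the position vector). We use the following facts from [1, §3]:
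$$\kappa^2=0,\qquad (d\kappa+\kappa d)[u]_w=w[u]_w,\qquad \mathcal P_j^-\Lambda^k=\{u\in\mathcal P_j\Lambda^k:\kappa[u]_{j+k}=0\}. \tag{2}$$

The hat function of a vertex $z$ is $\lambda_z$. The function $\chi=\sum_{f\notin\Gamma}\prod_{z\in f}\lambda_z$, summed over nonempty faces, vanishes exactly on $\Gamma$. If $u$ is smooth and vanishes near $\Gamma$, then $u/\chi$ is a smooth function of the $\lambda_z$. Approximating it in $C^1$ by polynomials shows that $u\in H_\Gamma\Lambda^k$. So our definition agrees with the usual one in the Lipschitz setting.

**Definition.** A complex $X=A(\mathcal K,\mathcal D)$, or a finite direct sum of such complexes, is *uniformly contractible* if there are linear maps $G,G_w:X^k\to X^{k-1}$ for $w\ge0$, and $J:X^k\to X^k$, such that:

- **(C1)** $dG+Gd=I-J$, and $J=0$ for $k\ge1$.
- **(C2)** $G_w$ has range in $F_w$, and $G_w=G$ on $F_w$.
- **(C3)** $\|Lu\|+\|dLu\|+\|Ldu\|\le C\|u\|$ for $L=G$ and for every $L=G_w$, with one constant $C$.

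It follows that $G$ preserves $F_w$, that $J$ is bounded, and that $dJ=Jd=0$.

## 3. A projection bounded in two Hilbert norms

In the language of [19], the next lemma passes from $K$-closedness to complementation.

**Lemma 1.** *Let $X$ be a vector space of countable dimension with inner product norms $\|\cdot\|_0$ and $\|\cdot\|_1$. Let $U\subset X$ be finite-dimensional. Suppose that for every $t>0$ there is a linear map $S_t:X\to X$ with $S_tU\subset U$ and*
$$\|u-S_tu\|_0+t\|S_tu\|_1\le M\min(\|u\|_0,\,t\|u\|_1)\qquad(u\in X). \tag{3}$$
*Then there is a projection onto $U$ of norm at most $1+12M$ in both norms.*

*Proof.* We use Arveson's distance formula [20] in the following form. A finite block matrix whose blocks $D_{ij}$ with $i\ge j$ are prescribed has a completion of norm $\max_s\|(D_{ij})_{i\ge s\ge j}\|$. The same holds with the inequalities reversed.

It suffices to construct the projection on each finite-dimensional $X'\supset U$. A diagonal argument along an exhaustion of $X$ then gives the result, because $U$ is finite-dimensional.

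Let $P_0,P_1$ be the two orthogonal projections of $X'$ onto $U$. Give $Y=X'/U$ its two quotient norms. The difference $D=P_0-P_1$ is a map $Y\to U$. If $y$ is the class of $u$ and $u_i=u-P_iu$, then $Dy=u_1-u_0$ and $\|u_i\|_i=\|y\|_i$. By (3), the elements $v'=(I-S_t)Dy$ and $v''=S_tDy$ of $U$ satisfy
$$Dy=v'+v'',\qquad \|v'\|_0+t\|v''\|_1\le M(\|y\|_0+t\|y\|_1). \tag{4}$$

Diagonalize the two inner products simultaneously on $U$ and on $Y$, and group the eigenvalues dyadically. This gives decompositions $U=\bigoplus U_i$ and $Y=\bigoplus Y_i$, orthogonal in both norms, such that
$$\|Z\,\cdot\|_0\le\|\cdot\|_1\le2\|Z\,\cdot\|_0,$$
where $Z$ is multiplication by $2^i$ on the $i$th block. Matrix norms below refer to $\|\cdot\|_0$.

Take $t=2^{-s}$ in (4). First let $y$ lie in the blocks $j\le s$ and project $Dy$ onto the blocks $i\ge s$. Then let $y$ lie in the blocks $j\ge s$ and project onto the blocks $i\le s$. We get
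$$\|(D_{ij})_{i\ge s\ge j}\|\le3M,\qquad \|(2^{i-j}D_{ij})_{i\le s\le j}\|\le3M .$$
Hence there are matrices $\mathsf A,\mathsf B$ of norm at most $3M$ with $\mathsf A_{ij}=D_{ij}$ for $i\ge j$ and $\mathsf B_{ij}=2^{i-j}D_{ij}$ for $i\le j$. Put
$$D_0=\mathsf A-(2^{j-i}\mathsf B_{ij}\mathbf 1_{i\ge j}),\qquad D_1=D-D_0 .$$
Comparing blocks gives $ZD_1Z^{-1}=\mathsf B-(2^{i-j}\mathsf A_{ij}\mathbf 1_{i<j})$.

Each block diagonal of a matrix has norm at most that of the matrix. Summing geometric series gives $\|D_0\|\le9M$ and $\|ZD_1Z^{-1}\|\le6M$. So $D_1$ has norm at most $12M$ with respect to $\|\cdot\|_1$. Regarding $D_0,D_1$ as maps on $X'$, the required projection is $P_0-D_0=P_1+D_1$. ∎

## 4. The reference simplex

Let $\hat T=\{x\in\mathbb R^n:x_i\ge0,\ \sum x_i\le1\}$. For $\alpha\subset\{1,\dots,n\}$, let $A_\alpha$ be the complex of polynomial forms on $\hat T$ with zero trace on $\{x_i=0\}$ for all $i\in\alpha$.

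**Proposition 2.** *Each $A_\alpha$ is uniformly contractible.*

The homotopy below is a variant of the regularized Poincaré operator of Costabel–McIntosh [21]. Boundary conditions are handled by dividing by the coordinate, as in Muñoz-Sola [22].

*Proof.* **Step 1: one variable.** Put $a=1/(2n)$ and fix $\rho\in C_c^\infty(a,2a)$ with integral $1$. For $\varphi\in C_c^\infty(a,2a)$ and $0\le t\le1$, define
$$M_t[\varphi]v(x)=\int\varphi(y)\,v((1-t)x+ty)\,dy .$$
Integration by parts gives
$$t\partial_xM_t[\varphi]=-(1-t)M_t[\varphi'],\qquad t\partial_tM_t[\varphi]=xM_t[\varphi']-M_t[(y\varphi)']. \tag{5}$$

For $\epsilon\in\{0,1\}$ consider the complex $x^\epsilon\mathbb R[x]\to\mathbb R[x]\,dx$. On $0$-forms set $g_tu=0$ and
$$s_tu=M_t[\rho]u-\epsilon\,t\,M_t[y\rho](u/x).$$
For $\epsilon=1$ this equals $(1-t)xM_t[\rho](u/x)$, so it vanishes at $0$. On $1$-forms set
$$s_t(v\,dx)=d\,s_t\!\int_0^xv,\qquad g_t(v\,dx)=-\partial_ts_t\!\int_0^xv .$$
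These maps depend polynomially on $t$ and do not increase weight. They satisfy $s_0=I$, $ds_t=s_td$ and $dg_t+g_td=-\partial_ts_t$.

Let $Hv(x)=\mathbf 1_{x>0}\,x^{-1}\int_0^xv$ be Hardy's operator, which is bounded on $L^2(\mathbb R)$. Let $\mu_t(x)=\mathbf 1_{x\ge at}\,t/x$ and $\psi=(y\rho)'$. For $x,t>0$, (5) gives
$$\begin{aligned}
s_tu&=M_t[\rho]u-\epsilon M_t[y\rho]\,\mu_tu,\\
s_t(v\,dx)&=(1-t)\big(M_t[\rho]v+\epsilon M_t[\psi]Hv\big)\,dx,\\
g_t(v\,dx)&=\big(xM_t[\rho]-M_t[y\rho]\big)v+\epsilon\big(xM_t[\psi]-M_t[y\psi]\big)Hv .
\end{aligned}\tag{6}$$

**Step 2: tensor products.** The complex $A_\alpha$ is the graded tensor product of $n$ of these complexes, with $\epsilon=1$ exactly for $i\in\alpha$. With the usual signs for graded tensor products, put
$$S_t=s_t\otimes\dots\otimes s_t,\qquad r_t=\sum_{i=1}^n s_t\otimes\dots\otimes g_t\otimes\dots\otimes s_t,\qquad R_t=\int_0^tr_{t'}\,dt' ,$$
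where $g_t$ is in position $i$. Then $I-S_t=dR_t+R_td$. So $G=R_1$ and $J=S_1$ satisfy (C1), and $G$ preserves every $F_w$.

By (6), each coefficient of $S_tu$ or $r_tu$ is a finite sum of terms $c(t,x)\mathsf T_tv$. Here $c$ is a fixed polynomial, $v$ is a coefficient of $u$, and
$$\mathsf T_t=\bigotimes_{i=1}^nM_t[\varphi_i]B_{t,i},\qquad B_{t,i}\in\{I,H,\mu_t\}.$$
For $x\in\hat T$, the value $\mathsf T_tv(x)$ uses $v$ only on the box $\prod_i[0,(1-t)x_i+t/n]\subset\hat T$. We may therefore extend $v$ by zero outside $\hat T$.

For $t\le\frac12$, $M_t[\varphi]$ is uniformly bounded on $L^2(\mathbb R)$ by Minkowski's inequality. For $t\ge\frac12$, it is uniformly bounded from $L^2(\mathbb R)$ to $L^2(0,1)$ by Cauchy–Schwarz. Together with (5), this gives the operator bounds on $L^2(\hat T)$
$$\|S_t\|+t\|\nabla S_t\|+\|r_t\|+t\|\nabla r_t\|\lesssim1,\qquad \|R_t\|\lesssim t. \tag{7}$$

**Step 3: $G$ is bounded from $L^2$ to $H^1$.** Differentiate $Gu$ with respect to $x_j$ and use (5). Apart from terms with uniformly bounded integrands, we obtain polynomial multiples of $\int_0^{1/2}\mathsf T_tv\,dt/t$, where now $\int\varphi_j=0$.

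Let $\theta(\xi)=\min(|\xi|,|\xi|^{-1})^{1/2}$, so that $|\hat\varphi_j|\lesssim\theta^2$. Let $\Theta_t$ be the Fourier multiplier $\theta(t\xi_j)$. The Fourier transform of $M_t[\varphi]v$ is
$$(1-t)^{-1}\hat\varphi\big(-t\xi/(1-t)\big)\,\hat v\big(\xi/(1-t)\big).$$
The other factors of $\mathsf T_t$ are uniformly bounded and act on other variables. So for $t\le\frac12$ and $\phi\in L^2(\mathbb R^n)$,
$$|(\mathsf T_tv,\phi)|\lesssim\|\Theta_tB_{t,j}v\|\,\|\Theta_t\phi\| .$$

By Plancherel, $\int_0^\infty\|\Theta_t\phi\|^2dt/t=2\|\phi\|^2$. Also $\int_0^\infty\|\Theta_tB_{t,j}v\|^2dt/t\lesssim\|v\|^2$. For $B_{t,j}=I$ or $H$ this is Plancherel again. For $B_{t,j}=\mu_t$ it follows from $\theta\le1$ and $\int_0^\infty\mu_t(x)^2dt/t\le1/(2a^2)$. Cauchy–Schwarz in $dt/t$ now gives
$$\|Gu\|_{H^1(\hat T)}\lesssim\|u\| .$$
Consequently $Gd=I-J-dG$ is bounded in $L^2$.

**Step 4: the maps $G_w$.** On $0$-forms, $u-S_tu=R_tdu$ and $dS_tu=S_tdu$. Hence (7) implies (3) for the $L^2$ and $H^1$ norms when $t\le1$. For $t>1$ take $S_t=0$. Lemma 1 gives projections of $A^0_\alpha$ onto its polynomials of degree at most any given number, uniformly bounded in both norms.

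The coefficient of $dx_\beta$ in a form in $A_\alpha^k$ ranges freely over $A^0_{\alpha\setminus\beta}$. Acting on coefficients, we obtain projections $Q_w$ of $A_\alpha^k$ onto $A_\alpha^k\cap F_w$, uniformly bounded in $L^2$ and $H^1$. Then $G_w=Q_wG$ satisfies (C2) and (C3). ∎

## 5. Stars

For a nonempty face $\sigma$ let
$$\operatorname{st}\sigma=\{f:f\cup\sigma\in\mathcal T\},\qquad \operatorname{st}_\Gamma\sigma=\{f:f\cup\sigma\in\Gamma\},\qquad A(\sigma)=A(\operatorname{st}\sigma,\operatorname{st}_\Gamma\sigma).$$
Here faces are identified with their vertex sets, and $|f|$ denotes the number of vertices.

**Proposition 3.** *Each $A(\sigma)$ is uniformly contractible, with a constant depending only on $n$ and $\gamma$.*

Call a linear map between our complexes *elementary* if, on each target element, it is a fixed finite linear combination of pullbacks by injective affine maps into source elements. Elementary maps commute with $d$, preserve every $F_w$, and are bounded in $L^2$.

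Call $X$ a *retract* of $Y$ if there are elementary maps $\iota:X\to Y$ and $\varrho:Y\to X$ with $\varrho\iota=I$. Uniform contractibility passes to retracts: use $\varrho G\iota$, $\varrho G_w\iota$ and $\varrho J\iota$.

We show that $A(\sigma)$ is a retract of a finite sum of complexes $A_\alpha$. This proves Proposition 3, because only finitely many combinatorial types of pairs $(\operatorname{st}\sigma,\operatorname{st}_\Gamma\sigma)$ occur.

### 5.1 Combinatorial facts

A complex is *Cohen–Macaulay* (CM) if the link of every face, including the empty face, has zero reduced real homology below its dimension. We use these standard facts [23, 24].

1. CM complexes are pure. Their links, cones and barycentric subdivisions are CM.
2. In a triangulated topological manifold, possibly with boundary, links of nonempty faces are CM.
3. (Rank selection.) Suppose the vertices of a CM complex $N$ are coloured so that every maximal face has exactly one vertex of each colour. Then the subcomplex $N_\alpha$ induced by a set $\alpha$ of colours is CM of dimension $|\alpha|-1$.

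Fix $z\in\sigma$. By facts 1 and 2, $A(\sigma)=A(z*L,z*D)$, where $L$ is CM of dimension $n-1$, and $D\subset L$ is void or CM of dimension $n-2$.

### 5.2 One stellar subdivision

Let $(\mathcal K',\mathcal D')$ arise from $(\mathcal K,\mathcal D)$ by stellar subdivision of a face $f=[v_0,\dots,v_l]$, $l\ge1$, at its barycentre $v_{l+1}$. Let $\mathcal N$ and $\mathcal N'$ be the links of $f$ in $\mathcal K$ and $\mathcal D$. The latter is void if $f\notin\mathcal D$.

**Claim.** *$A(\mathcal K,\mathcal D)$ is a retract of*
$$A(\mathcal K',\mathcal D')\oplus A\big(f*\mathcal N,\ (\partial f*\mathcal N)\cup(f*\mathcal N')\big). \tag{8}$$

*Proof.* Let $\Sigma$ be the boundary of the abstract simplex on $v_0,\dots,v_{l+1}$, and let $f_i$ be its facet omitting $v_i$. Then $f_{l+1}=f$, and $f_0,\dots,f_l$ are the pieces of the subdivided face.

For $i\le l$, let $\Phi_i:\Sigma*\mathcal N\to f_i*\mathcal N$ be the simplexwise affine map that sends $v_i$ to the barycentre of $v_{i+1},\dots,v_{l+1}$ and fixes all other vertices. It has three properties:

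- It is the identity on $f_i*\mathcal N$.
- For $j<i$ it maps $f_j*\mathcal N$ into itself.
- For $j>i$ it is injective on each simplex of $f_j*\mathcal N$, because $\Phi_i(v_i)$ has a positive $v_j$-coordinate.

Given $u\in A(\mathcal K',\mathcal D')$, define forms on $\Sigma*\mathcal N$ by
$$e_{-1}=0,\qquad e_i=e_{i-1}+\Phi_i^*\big((u-e_{i-1})|_{f_i*\mathcal N}\big).$$
By induction, the added term vanishes on $f_j*\mathcal N$ for $j<i$, and $e_i=u$ on $f_j*\mathcal N$ for $j\le i$. In particular only injective pullbacks contribute, so $u\mapsto e_i$ is elementary. Each $e_i$ vanishes on $\Sigma*\mathcal N'$, which $\Phi_i$ preserves.

Let $\varrho_1u$ equal $e_l$ on $f*\mathcal N$, and $u$ on the faces not containing $f$. The definitions agree on $\partial f*\mathcal N$. So $\varrho_1:A(\mathcal K',\mathcal D')\to A(\mathcal K,\mathcal D)$ is elementary.

The inclusion $\iota_1$ in the opposite direction is also elementary. For $u\in A(\mathcal K,\mathcal D)$, the difference $u-\varrho_1\iota_1u$ vanishes on all faces not containing $f$, and hence lies in the second summand of (8). The maps $u\mapsto(\iota_1u,\,u-\varrho_1\iota_1u)$ and $(u',b)\mapsto\varrho_1u'+b$ prove the claim. ∎

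Now subdivide the faces of $L$ in order of decreasing dimension, ending with the barycentric subdivision $\operatorname{sd}L$. When $f$ is subdivided, its current link in $L$ consists of the chains of original faces strictly containing $f$. That link is therefore $N=\operatorname{sd}\operatorname{lk}_Lf$. Its link in $D$ is likewise $N'=\operatorname{sd}\operatorname{lk}_Df$.

By the claim, $A(\sigma)$ is a retract of a finite sum of complexes
$$X_f=A\big(z*f*N,\ z*((\partial f*N)\cup(f*N'))\big).$$
The fully subdivided complex is the case $f=\emptyset$, with $\partial f$ void.

### 5.3 Splitting $X_f$

The following argument is a relative version of Garsia's bases for balanced complexes [25].

Put $q=n-|f|$. Colour each vertex of $N$ by the cardinality of the face of $\operatorname{lk}_Lf$ that it represents. Then $N$ is CM with colours $1,\dots,q$. The complex $N'$ is void or CM with colours $1,\dots,q-1$.

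Let $\alpha\subset\{1,\dots,q\}$. By rank selection, $\tilde H^i(N_\alpha)=0$ for $i<|\alpha|-1$, and $\tilde H^i(N'_\alpha)=0$ for $i<|\alpha|-2$. The exact sequence of the pair, with augmented cochains, gives
$$\tilde H^i(N_\alpha,N'_\alpha)=0\qquad(i<|\alpha|-1). \tag{9}$$

Let $W$ be the space of real functions on the maximal faces of $N$. Let $W_\alpha$ consist of the functions that depend only on the subface with colour set $\alpha$, and vanish when that subface is in $N'$. Then $W_\beta\subset W_\alpha$ for $\beta\subset\alpha$, and $W_{\{1,\dots,q\}}=W$. Choose a complement $U_\alpha$ of $\sum_{\beta\subsetneq\alpha}W_\beta$ in $W_\alpha$.

By purity, the $i$-cochains of $(N_\alpha,N'_\alpha)$ form the direct sum of the $W_\beta$ with $\beta\subset\alpha$ and $|\beta|=i+1$. The coboundary consists of signed inclusions. So the top cohomology is isomorphic to $U_\alpha$. By (9), the Euler characteristic gives
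$$\dim U_\alpha=\sum_{\beta\subset\alpha}(-1)^{|\alpha\setminus\beta|}\dim W_\beta .$$
Möbius inversion yields $\dim W_\alpha=\sum_{\beta\subset\alpha}\dim U_\beta$. These $U_\beta$ span $W_\alpha$, so
$$W_\alpha=\bigoplus_{\beta\subset\alpha}U_\beta\quad\text{for all }\alpha. \tag{10}$$

Give the vertices of $f$ the colours $q+1,\dots,n$. Identify every element of $z*f*N$ with $\hat T$ by sending $z$ to $0$ and the vertex of colour $i$ to the $i$th unit vector. A form in $X_f$ is then exactly a $W$-valued polynomial form on $\hat T$ such that:

- its trace on $\{x_i=0\}$ is zero for $i>q$;
- for each $\alpha$, its trace on $\{x_i=0\text{ for all }i\in\{1,\dots,q\}\setminus\alpha\}$ has values in $W_\alpha$.

By (10), the second condition says precisely that the $U_\beta$-component has zero trace on $\{x_i=0\}$ for every $i\in\beta$. Thus
$$X_f\cong\bigoplus_\beta A_{\beta\cup\{q+1,\dots,n\}}\otimes U_\beta ,$$
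with elementary maps in both directions. This proves Proposition 3. ∎

## 6. Gluing with hat functions

**Proposition 4.** *There is a linear map $\tilde\pi:A\to A$ that commutes with $d$, is the identity on $V$, and satisfies, for every element $T$,*
$$\|\tilde\pi u\|_T\lesssim\|u\|_{\omega_T},\qquad \deg(\tilde\pi u|_T)\le p_T^0+m+n+1 .$$

*Proof.* We use Weil's Čech–de Rham argument [26, §§8–9]. A double complex is also used in [4].

Put $C^{-1}=A$. For $j\ge0$, let $C^j$ consist of the alternating families $c_\sigma\in A(\sigma)$ indexed by ordered $j$-dimensional faces. Define $\delta:C^{j-1}\to C^j$ and $E:C^j\to C^{j-1}$ by
$$(\delta c)_{z_0\dots z_j}=\sum_i(-1)^ic_{z_0\dots\hat z_i\dots z_j},\qquad (Ec)_\sigma=\sum_z\lambda_zc_{z\sigma}.$$
In $\delta$ the terms are restricted to the smaller star. In $E$ they are extended by zero. The term $\lambda_zc_{z\sigma}$ belongs to $A(\sigma)$: it vanishes on faces not containing $z$, and a face of $\operatorname{st}_\Gamma\sigma$ containing $z$ lies in $\operatorname{st}_\Gamma(z\sigma)$.

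We have $\delta^2=0$ and $d\delta=\delta d$. Since $\sum\lambda_z=1$, we also have $E\delta+\delta E=I$, which reads $E\delta=I$ on $C^{-1}$.

Let $G$ and $J$ from Proposition 3 act componentwise. Put $a_{-1}=I$ and, for $j\ge0$,
$$a_j=(G\delta)^{j+1}:A\to C^j,\qquad \ell_j=J\delta a_{j-1},\qquad b_j=E(dE)^j:C^j\to A .$$
We claim that
$$da_j+(-1)^ja_jd=\delta a_{j-1}-\ell_j,\qquad b_{j+1}\delta=b_jd-(-1)^jdb_j. \tag{11}$$

For the first identity, (C1) gives $da_j=\delta a_{j-1}-\ell_j-G\delta\,da_{j-1}$. Moreover $G\delta\,da_{j-1}=(-1)^ja_jd$. This is clear for $j=0$. For $j\ge1$ it follows by induction, since $\delta^2=0$ and $G$ annihilates the $0$-forms $\delta\ell_{j-1}u$.

For the second identity, $b_{j+1}\delta=b_jd(I-\delta E)=b_jd-b_j\delta\,dE$. Moreover $b_j\delta\,dE=(-1)^jdb_j$. For $j=0$ this follows from $b_0\delta=I$, and for $j\ge1$ from induction and $d^2=0$.

By (11),
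$$(-1)^j(db_ja_j+b_ja_jd)=b_j\delta a_{j-1}-b_{j+1}\delta a_j-b_j\ell_j .$$
Summing over $0\le j\le n$ and using $C^{n+1}=0$ gives
$$I=\Pi+dK+Kd,\qquad \Pi=\sum_jb_j\ell_j,\qquad K=\sum_j(-1)^jb_jG\delta a_{j-1}. \tag{12}$$
In particular $\Pi$ commutes with $d$.

Let $w_\sigma=n+\max\{p^0_T:T\cap\sigma\ne\emptyset\}$, and let $\tilde G$ act as $G_{w_\sigma}$ on the component $\sigma$. Define
$$\tilde K=\sum_j(-1)^jb_j\tilde G\delta a_{j-1},\qquad \tilde\pi=\Pi+d\tilde K+\tilde Kd .$$
This map commutes with $d$.

*Reproduction.* The component $(\delta a_{j-1}u)_\sigma$ is obtained from $u$ on the stars of the vertices of $\sigma$, by maps that do not increase weight. For $u\in V$ its weight is therefore at most $w_\sigma$. By (C2), $\tilde K=K$ on $V$. Since $dV\subset V$, (12) gives $\tilde\pi u=u$.

*Degree.* The restriction $(b_jc)|_T$ involves only the $c_\sigma|_T$ with $\sigma\subset T$, and $b_j$ raises the degree by at most one. The components of $\ell_ju$ are constants. Finally, $w_\sigma\le p_T^0+m+n$ for $\sigma\subset T$, by (1). This gives the degree bound. It also shows that $\tilde\pi u|_T$ depends only on $u|_{\omega_T}$.

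*Boundedness.* All estimates are local. The maps $\delta$, $G$ and $J$ are bounded in $L^2$. The map $\tilde G$ is bounded from $L^2$ to the graph norm of $d$, and $b_j$ is bounded in the graph norm. This bounds $\Pi$ and $d\tilde K$.

In $\tilde Kd$, the term $j=0$ is $E(\tilde Gd)\delta$, which is bounded by (C3). For $j\ge1$, the factor $a_{j-1}d=(G\delta)^{j-1}(Gd)\delta$ is bounded in $L^2$ by (C3), and so is $b_j\tilde G\delta$. ∎

## 7. Cancelling the excess degree with bubbles

A *bubble* on a face $f$ is a polynomial form on $f$ with zero trace on all proper faces. For $j\ge1$ put
$$\|u\|_{j,g}^2=\|\operatorname{tr}_gu\|_g^2+j^{-2}\|d\operatorname{tr}_gu\|_g^2 .$$
Note that $\|du\|_{j,g}\le j\|u\|_{j,g}$. The norms with indices $j$ and $j-1$ are uniformly equivalent for $j\ge2$.

**Lemma 5 (smooth representatives).** *Let $j\ge2$, and let $u$ be a form of degree at most $j+M$ on a face $f$ of dimension $l\ge1$. There is a polynomial form $\tilde u$ on $f$ with $\deg(u-\tilde u)\le j-2$ and*
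$$\|\tilde u\|_{j,g}\le C(n,M)\,j^{(l-\dim g)/2}\|u\|_f\quad\text{for all faces }g\subset f .$$

*Proof.* Identify $f$ with the reference $l$-simplex. Put $t=1/(2j)$, and let $\mathsf M=M_t[\rho]^{\otimes l}$ act on coefficients. It multiplies the leading part of a polynomial of degree $i$ by $(1-t)^i$. Define $\tilde u$ by
$$u-\tilde u=\prod_{i=j-1}^{j+M}\big(I-(1-t)^{-i}\mathsf M\big)u .$$
The right side has degree at most $j-2$. Since $(1-t)^{-i}\le2^{M+1}$, expanding the product gives $\tilde u=\mathsf Mv$ with $\|v\|_f\le C(n,M)\|u\|_f$.

By (5) and Cauchy–Schwarz,
$$|\mathsf Mv(x)|^2+t^2|\nabla\mathsf Mv(x)|^2\lesssim t^{-l}\int_{f\cap B(x,Ct)}|v|^2 .$$
Integrating over $x\in g$ gives a bound $Ct^{\dim g-l}\|v\|_f^2$. ∎

**Lemma 6 (extension).** *A bubble $y\in\mathcal P_j^-\Lambda^k(g)$ has a conforming extension $\mathcal E_jy$ to the mesh, linear in $y$ and of degree at most $j$. It vanishes on faces not containing $g$, and*
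$$\|\mathcal E_jy\|_{j,g'}\lesssim j^{-(\dim g'-\dim g)/2}\|y\|_{j,g}\qquad(g'\supset g). \tag{13}$$

*Proof.* Let $s=\sum_{z\in g}\lambda_z$ and $P=s^{-1}\sum_{z\in g}\lambda_zz$. Put $\mathcal E_jy=s^{j+k}P^*y$.

The space $\mathcal P_j^-\Lambda^k(g)$ is spanned by the forms $\lambda^\nu\phi$, where $|\nu|=j-1$ and $\phi$ is a Whitney $k$-form [1, §4]. Since $P^*\phi=s^{-k-1}\phi$, the map $\mathcal E_j$ sends $\lambda^\nu\phi$ to the same expression in the global hat functions. So $\mathcal E_jy$ is conforming and has degree at most $j$. Its trace on $g'$ is determined linearly by the trace of $y$ on $g\cap g'$, which is zero unless $g\subset g'$.

Let $c=\dim g'-\dim g\ge1$. From $|DP|\lesssim1/s$ we get
$$|\mathcal E_jy|+j^{-1}|d\mathcal E_jy|\lesssim s^{j-1}\big(|y|+j^{-1}|dy|\big)\circ P .$$
Write points of $g'$ as $s\xi+(1-s)\eta$, with $\xi\in g$ and $\eta$ in the opposite face. The Jacobian is a constant times $s^{\dim g}(1-s)^{c-1}$. Since $\int_0^1s^{2j-2}(1-s)^{c-1}ds\lesssim j^{-c}$, (13) follows. ∎

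**Lemma 7 (bubbles with a given leading part).** *Let $j\ge2$, and let $v\in\mathcal P_j^-\Lambda^k(f)$ have traces of degree less than $j$ on all proper faces. There is a bubble $b\in\mathcal P_j^-\Lambda^k(f)$ with $\deg(v-b)<j$ and $\|b\|_{j,f}\lesssim\|v\|_f$.*

*Proof.* We use induction on $l=\dim f$, for all $k$ at once. For $l=0$ take $b=0$.

We first show that every bubble $k$-form $y$ of degree less than $j$ on a proper face $g$ has an extension $\mathcal E'y$ of degree less than $j$, with the vanishing property of Lemma 6 and the bound (13).

For $k=0$ take $\mathcal E'y=\mathcal E_{j-1}y$. For $k\ge1$ put $w=j-1+k$. The leading part of $\kappa y/w\in\mathcal P_j^-\Lambda^{k-1}(g)$ has zero traces. By induction there is a bubble $c\in\mathcal P_j^-\Lambda^{k-1}(g)$ with
$$[c]_w=\kappa[y]_w/w,\qquad \|c\|_{j,g}\lesssim j^{-1}\|y\|_g .$$
By (2), $[y-dc]_w=\kappa d[y]_w/w$. So $y-dc$ is a bubble in $\mathcal P^-_{j-1}\Lambda^k(g)$. The form
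$$\mathcal E'y=\mathcal E_{j-1}(y-dc)+d\mathcal E_jc$$
has the required properties.

Now start from the representative $\tilde v$ of Lemma 5. For $i=0,\dots,l-1$ in turn, subtract the extensions $\mathcal E'$ of the current traces on the $i$-dimensional faces. At that stage these traces are bubbles of degree less than $j$. The leading part never changes. By (13), the bounds $\|\cdot\|_{j,g}\lesssim j^{(l-\dim g)/2}\|v\|_f$ persist on all faces $g\subset f$. The final form is the required bubble. ∎

**Proposition 8.** *There is a projection $\tau$ of $A$ onto $V$ that commutes with $d$ and satisfies*
$$\|\tau u\|_T\le C(n,m,M)\|u\|_T\quad\text{whenever }\deg(u|_T)\le p_T^0+M .$$

*Proof.* We remove one weight at a time, on faces of one dimension at a time. For $1\le l\le n$ and $w\ge0$, let $Y_{l,w}$ be the subcomplex of forms $u\in A$ with
$$\operatorname{tr}_gu\in V(g)\ \text{ if }\dim g<l,\qquad \operatorname{tr}_fu\in V(f)+F_w\ \text{ if }\dim f=l .$$

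**The correction.** Fix $l$ and $w\ge1$. Call $(f,k)$ *active* if $j:=w-k>p_f^k$. Then $j\ge2$, and $(g,k)$ is active for all $g\subset f$. By the definition of $V$, an active pair satisfies
$$V^k(f)\subset F_{w-1},\qquad V^{k+1}(f)\subset\{v\in F_w:\kappa[v]_w=0\}. \tag{14}$$

Let $u\in Y_{l,w}$ be a $(k+1)$-form, and let $(f,k)$ be active with $\dim f=l$. By (14), $\operatorname{tr}_fu\in F_w$, and $\kappa[\operatorname{tr}_fu]_w$ has zero traces on proper faces. Let $b_f(u)\in\mathcal P_j^-\Lambda^k(f)$ be the bubble of least norm $\|\cdot\|_{j,f}$ with
$$[b_f(u)]_w=\kappa[\operatorname{tr}_fu]_w/w .$$
It exists by Lemma 7 and depends linearly on $u$. Applying that lemma to $\kappa u'/w$ gives
$$\|b_f(u)\|_{j,f}\lesssim j^{-1}\|u'\|_f\quad\text{for every }u'\in F_w\text{ on }f\text{ with }[u']_w=[\operatorname{tr}_fu]_w. \tag{15}$$

Put $Bu=\sum_f\mathcal E_jb_f(u)$, summed over the $l$-dimensional faces with $(f,k)$ active, and set
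$$\tau_{l,w}=I-dB-Bd .$$
If $f\in\Gamma$ then $b_f(u)=0$, so $Bu\in A$. The map $\tau_{l,w}$ commutes with $d$. By (14), $B$ vanishes on $Y_{l,w-1}$, so $\tau_{l,w}$ is the identity there.

**The range is $Y_{l,w-1}$.** Traces on faces of dimension less than $l$ are unchanged. Let $u$ be a $k$-form and $\dim f=l$. There are three cases.

- Suppose $(f,k)$ is active. Then so is $(f,k-1)$ if $k\ge1$. With $y=[\operatorname{tr}_fu]_w$, the new leading part is $y-(d\kappa+\kappa d)y/w=0$.
- Suppose $(f,k-1)$ is active but $(f,k)$ is not. Then $p_f^{k-1}=p_f^k=w-k$, so $V^k(f)=\mathcal P^-_{w-k}\Lambda^k(f)$. The new leading part is $y-d\kappa y/w=\kappa dy/w$. So the new trace lies in $V^k(f)$ by (2).
- Otherwise all $k$-forms in $F_w$ on $f$ already belong to $V^k(f)$, and the trace is unchanged.

**Definition of $\tau$.** For $l=1,\dots,n$ in turn, apply $\tau_{l,w}$ with $w$ decreasing from a sufficiently large value to $1$. The result does not depend on the starting values. Since $Y_{n,0}=V$, this defines a commuting projection $\tau$ onto $V$.

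**The bound.** Fix $T$ with $\deg(u|_T)\le p_T^0+M$. A step does nothing on $T$ if the weight of its input on $T$ is less than $w$. Otherwise its correction has weight at most $w$. So the degree on $T$ never increases.

An active pair with $f\subset T$ has $w>p_f^k+k\ge p_f^0\ge p_T^0-m$. Therefore at most $n(M+m+n)$ steps act on $T$. In each of them, the input has degree at most $j+M+m+n$ on $T$, so Lemma 5 applies with a uniform constant.

Consider one such step and an active pair $(f,k)$ with $f\subset T$. Let $u$ now denote the input, and $\tilde u$ its representative on $T$ from Lemma 5.

If $u$ is a $(k+1)$-form, take $u'=\operatorname{tr}_f\tilde u$ in (15). With (13) this gives
$$\|d\mathcal E_jb_f(u)\|_T\lesssim j\cdot j^{-(n-l)/2}\cdot j^{-1}\|\tilde u\|_{j,f}\lesssim\|u\|_T .$$
If $u$ is a $k$-form, apply (15) to $du$ with $u'=d\operatorname{tr}_f\tilde u$. This gives
$$\|\mathcal E_jb_f(du)\|_T\lesssim j^{-(n-l)/2}\|\tilde u\|_{j,f}\lesssim\|u\|_T .$$
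So each step is uniformly bounded on $T$, and the proposition follows. ∎

## 8. Proof of the theorem and consequences

**Proof of the Theorem.** On $A$ put $\pi=\tau\tilde\pi$. By Propositions 4 and 8, with $M=m+n+1$, this is a commuting projection onto $V$ with $\|\pi u\|_T\lesssim\|u\|_{\omega_T}$.

The Euclidean $L^2(T)$ norm of a $k$-form is equivalent to $h_T^{n/2-k}$ times the norm used so far. Element sizes are comparable on $\omega_T$, so the same estimate holds in the Euclidean norms.

The space $A^k$ is dense in $L^2\Lambda^k$, since it contains all polynomial forms multiplied by element bubbles. Hence $\pi^k$ extends to $L^2\Lambda^k$ with the same bound. Commutation extends to $H_\Gamma\Lambda^k$ by continuity. ∎

Summing over elements shows that $\pi$ is uniformly bounded on $L^2(\Omega)$. The constants in Corollaries 9–11 depend only on $n$, $\gamma$ and $m$.

**Corollary 9 (simultaneous local best approximation).** *For $u\in H_\Gamma\Lambda^k$,*
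$$\|u-\pi u\|_T\le C\inf_{v\in V^k}\|u-v\|_{\omega_T},\qquad \|d(u-\pi u)\|_T\le C\inf_{v\in V^{k+1}}\|du-v\|_{\omega_T}.$$
*If $du\in V^{k+1}$, there is $v\in V^k$ with $dv=du$ and $\|v\|\le C\|u\|$. In particular, discrete Poincaré constants are at most $C$ times the continuous ones.*

*Proof.* Use $u-\pi u=(I-\pi)(u-v)$ and commutation. For the last assertions take $v=\pi u$. ∎

**Corollary 10 (interpolation norms).** *For $0<s<1$, the norm obtained by interpolating between $(V^0,\|\cdot\|_{L^2})$ and $(V^0,\|\cdot\|_{H^1})$ is uniformly equivalent to the norm of $[L^2,H^1_\Gamma]_s$.*

*Proof.* The inclusion of $V^0$ and its left inverse $\pi^0$ are bounded in both endpoint norms. Interpolate both maps. ∎

For simplicial meshes satisfying (1), this extends the two-dimensional result of [16] to every dimension.

In the last two corollaries, $\Omega\subset\mathbb R^n$ is a Lipschitz polyhedron. The first gives dual spaces of the kind used in [18], now with degree-independent stability.

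**Corollary 11 (local dual bases).** *Let $\Gamma=\emptyset$, and let $\{\xi_i\}$ be an orthonormal basis of the discontinuous space $V^n$, with $\xi_i$ supported in an element $T_i$. There are $\psi_i\in H_0^1$, supported in $\omega_{T_i}$, with $(\xi_i,\psi_j)=\delta_{ij}$. For $\mathcal W=[L^2,H^1_0]_s$, $0\le s\le1$, they satisfy*
$$\|v\|_{\mathcal W'}\le C\sup_{0\ne\psi\in\operatorname{span}\{\psi_i\}}\frac{(v,\psi)}{\|\psi\|_{\mathcal W}}\qquad(v\in V^n).$$

*Proof.* Let $P=(\pi^n)^*$ and $\psi_i=P\xi_i$. Biorthogonality and the supports follow from the Theorem, and the $\psi_i$ span the range of $P$.

For $\phi\in L^2$ and $u\in H(\mathrm{div})$ we have $(P\phi,\operatorname{div}u)=(\phi,\operatorname{div}\pi^{n-1}u)$. The right side is $L^2$-continuous in $u$, because $\pi^{n-1}$ is bounded and has finite rank. So $P\phi\in H^1_0$.

If $\phi\in H_0^1$, the same identity gives $\nabla P\phi=(\pi^{n-1})^*\nabla\phi$. Thus $P$ is uniformly bounded on $L^2$ and $H_0^1$, and hence on $\mathcal W$. The estimate follows from $(v,\phi)=(v,P\phi)$ for $v\in V^n$. ∎

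**Corollary 12 ($hp$ discrete compactness).** *Let $\Gamma$ be empty or all of $\partial\Omega$. Consider a sequence of spaces $V_\nu$ with fixed $\gamma$ and $m$ such that $\max_Th_T/p_T^0\to0$. Then $\pi_\nu\to I$ strongly in $L^2$. If $v_\nu\in V_\nu^k$ is bounded in $H_\Gamma\Lambda^k$ and orthogonal to the closed forms in $V_\nu^k$, then a subsequence converges in $L^2$.*

*Proof.* By uniform boundedness, it suffices to prove strong convergence for smooth $u$ compactly supported in the interior of $\Omega$. We use Corollary 9 with two choices of $v$.

First, if $\omega_T$ misses $\Gamma$, take a Whitney form that equals, on $\omega_T$, the value of $u$ at a point of $T$. If $\omega_T$ meets $\Gamma$, take $v=0$. This gives $\|u-\pi_\nu u\|_T\le C_uh_T\operatorname{vol}(T)^{1/2}$.

Second, approximate the coefficients of $u$ on each element by polynomials vanishing on its boundary. Such polynomials are dense in $L^2(\hat T)$, and the pulled-back coefficients form a precompact set. This gives $\|u-\pi_\nu u\|_T\le\eta_u(p_T^0)\operatorname{vol}(T)^{1/2}$, where $\eta_u(p)\to0$ as $p\to\infty$.

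The hypothesis implies $\max_T\min(h_T,\eta_u(p_T^0))\to0$. Strong convergence follows.

Now let $u_\nu$ be the $L^2$-orthogonal projection of $v_\nu$ onto the complement of the closed forms in $H_\Gamma\Lambda^k$. Then $du_\nu=dv_\nu$. The forms in $H_\Gamma\Lambda^k$ orthogonal to all closed forms embed compactly in $L^2$ [27]. So a subsequence of $u_\nu$ converges in $L^2$.

The form $v_\nu-\pi_\nu u_\nu$ is discrete and closed. It is therefore orthogonal to both $v_\nu$ and $u_\nu$. Hence
$$\|v_\nu-u_\nu\|\le\|\pi_\nu u_\nu-u_\nu\|\to0$$
along the subsequence. ∎

For $n=3$ and $k=1$, this is the discrete compactness property that excludes spurious Maxwell eigenvalues. It holds here for simultaneous mesh refinement and variable degree.
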